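\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\GCb}{\mathsf{GC}^{\mathrm{bi}}}
\newcommand{\GCt}{\mathsf{GC}^{\geq 2}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\grt}{\mathfrak{grt}}
\DeclareMathOperator{\otr}{otr}
\DeclareMathOperator{\str}{str}
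\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}

\title{The graph complex and products of Borel classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Kontsevich graph complex $\GC_2$ has non-zero cohomology in every even loop order $g$ and every degree $k\equiv 3 \pmod 4$ with $0\leq k\leq g-3$. In particular its top degree cohomology is infinite dimensional, and $B\mathrm{Diff}_\partial(D^4)$ has infinitely many non-zero rational homotopy groups. The classes correspond to products of Borel classes of $\GL(n,\Z)$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
We extend the connection between the Kontsevich graph complex and the stable cohomology of $\GL(n,\Z)$ from the Borel classes to their products, and thereby obtain explicit graph cohomology classes of arbitrarily large degree.

The graph complex $\GC_2$ is a dg Lie algebra spanned by connected graphs with vertices of valence at least three, see Section \ref{sec:graphs}. A graph with $e$ edges and loop order $g$ has degree $k=e-2g$. We write $H^k_g$ for the cohomology in degree $k$ and loop order $g$. It vanishes unless
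\[
0\leq k\leq g-3,
\]
and the top degree $H^{g-3}_g$ is the space of trivalent graphs, oriented by an ordering of the edges, modulo the IHX relation.

Degree zero is by now well understood. Willwacher \cite{Wgrt} identified it with the Grothendieck--Teichm\"uller Lie algebra $\grt_1$. For each odd $b\geq 3$ there is a class $\sigma_b\in H^0_b$ that pairs non-trivially with the wheel graph $W_b$, and we fix any such class. A proof of the Deligne--Drinfeld conjecture, which says that $\grt_1$ is free on one generator in each odd weight $b\geq 3$, has recently appeared \cite{OAI,WDD}. One way to obtain a class $\sigma_b$ (over $\R$) is to integrate the Borel form
\[
\omega^{2b-1}=\operatorname{tr}\bigl((\Lambda_\Gamma^{-1}d\Lambda_\Gamma)^{2b-1}\bigr)
\]
over the simplex of metrics on a graph $\Gamma$, where $\Lambda_\Gamma$ is the Laplacian on $H_1(\Gamma)$ \cite{Brown,BS}. Brown--Chan--Galatius--Payne \cite{BCGP}, Brown--Panzer--Portner \cite{BPP} and Patzt--Willwacher \cite{PW} have developed the resulting relation between degree zero and the homology of $\GL(n,\Z)$.

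Much less is known in positive degrees. There are computer calculations in low loop orders \cite{BM,W11}. The spectral sequence of Khoroshkin--Willwacher--\v Zivkovi\'c \cite{KWZ} forces classes to exist that cancel the commutators in $\grt_1$. Borinsky's Euler characteristic asymptotics \cite{Borinsky} show that the total cohomology grows super-exponentially. Neither argument produces a class in a prescribed large degree. To our knowledge it was also open whether $H^{g-3}_g$, which is non-zero for $g=3,6,10$, is non-zero for infinitely many $g$.

Let $L_m$ be the loop graph with $m$ bivalent vertices. For odd $a,b\geq 3$ set
\[
X_{a,b}:=[L_{2a-1},\sigma_b]\in H^{2a-3}_{b+1}.
\]
Up to sign, one replaces a vertex of $\sigma_b$ by a $(2a-1)$-gon in all possible ways and discards the graphs with bivalent vertices. No graph remains if $b<2a-1$. Our main result is that this is the only reason for $X_{a,b}$ to vanish.

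\begin{introthm}\label{thm:main}
Let $a\geq 3$ and $b\geq 2a-1$ be odd. Then $X_{a,b}\neq 0$. Consequently
\[
H^k_g\neq 0\qquad\text{for all even $g$ and all $k\equiv 3\!\!\pmod 4$ with $0\leq k\leq g-3$.}
\]
\end{introthm}

For $b=2a-1$ the class is trivalent. It is a multiple of the sum of all graphs obtained by joining the vertices of two $b$-gons along a bijection.

Watanabe \cite[Theorem 1.1]{Watanabe} showed that the dimension of $\pi_{g-1}B\mathrm{Diff}_\partial(D^4)\otimes \Q$ is at least that of $H^{g-3}_g$. Chan--Galatius--Payne \cite{CGP} identified the top weight quotient of $H^{4g-6-k}(\mathcal M_g;\Q)$ with the dual of $H^k_g$. Theorem \ref{thm:main} therefore has the following consequences.

\begin{introcor}\label{cor:main} $ $
\begin{enumerate}[(i)]
\item We have $H^{g-3}_g\neq 0$ for $g=6,10,14,18,\dots$.
\item We have $\pi_{4j+1}B\mathrm{Diff}_\partial(D^4)\otimes\Q\neq 0$ for all $j\geq 1$.
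\item For $g$ even, $H^i(\mathcal M_g;\Q)$ has a non-zero top weight quotient for every $i\equiv 3 \pmod 4$ with $3g-3\leq i\leq 4g-9$.
\end{enumerate}
\end{introcor}

Next, let $\nabla$ be the operation of adding an edge. Filtering $(\GC_2,d+\nabla)$ by loop order gives the spectral sequence of \cite{KWZ}, which is compared with Quillen's spectral sequence for $K(\Z)$ in \cite{PW}. Its differential $d_j$ raises the loop order by $j$.

\begin{introthm}\label{thm:ss}
Let $a\geq 3$ and $b\geq 2a-1$ be odd. Then $X_{a,b}$ and $[\sigma_a,\sigma_b]$ define non-zero classes on the page $E_{a-1}$, and $d_{a-1}X_{a,b}$ is a non-zero multiple of $[\sigma_a,\sigma_b]$. In particular, every even page has a non-zero differential.
\end{introthm}

Brown \cite{Brown} conjectured that the products of Borel forms, and even the free Lie algebra on them, account for non-zero graph cohomology classes. A strong version of this conjecture fails \cite{W11}. We show that products with any number of factors do give rise to graph cohomology.

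\begin{introthm}\label{thm:products}
Let $r\geq 1$, let $\binom r2+2\leq a_1<\dots<a_r$ be odd, and put $k_0=\sum_i(2a_i-3)$. The following hold for all sufficiently large odd $b$, and for all odd $b\geq 2a_1-1$ if $r=1$.
\begin{enumerate}[(i)]
\item There is a rational graph cycle $z$ of loop order $b+\binom{r+1}2$ with
\[
\int_z \omega^{2a_1-1}\wedge\dots\wedge\omega^{2a_r-1}\wedge\omega^{2b-1}=\zeta(a_1)\cdots\zeta(a_r)\zeta(b).
\]
For $r=1$ it pairs non-trivially with $X_{a_1,b}$.
\item We have $H^{k_0-2j}_{b+r+j}\neq 0$ for some $0\leq j\leq\binom r2$.
\end{enumerate}
\end{introthm}

For example, taking $(a_1,a_2)=(3,2l+1)$ shows that $H^{4l}(\GC_2)\oplus H^{4l+2}(\GC_2)$ is infinite dimensional for each $l\geq 2$.

The proofs rest on a generalization of the wheel cycles. Like the wheels, our cycles consist of graphs in which all vertices but one are trivalent, and they are closed under both contraction and deletion of edges. We show that the values of a Maurer--Cartan element on these cycles satisfy a quadratic recursion (Proposition \ref{prop:recursion}). We then solve the recursion for the weight system of the queer Lie superalgebra. It is essential to treat the odd trace of the identity, which is zero for actual matrices, as an indeterminate.

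Several ingredients have well known precursors. The action of graphs on odd symplectic spaces, and the construction of graph cycles from solutions of the master equation, are due to Kontsevich \cite{Kon94,Kon97}. Weight systems from Lie algebras in tensor categories appear in Vogel's work \cite{Vogel}, and the queer algebra was related to ribbon graphs by Barannikov \cite{Barannikov}. Marking one or two vertices of a graph is the first step of Willwacher's map to $\grt_1$ \cite{Wgrt}, and our equation \eqref{equ:two vertex} is a nonlinear variant of the Kashiwara--Vergne divergence equation \cite{AT}.

\section{Graph complexes}\label{sec:graphs}

\subsection{Definition and recollections}
We use the conventions of \cite{PW}. A graph comes with an ordering of its edges, and reordering multiplies it by the sign of the permutation. All Koszul signs refer to the number of edges. The pre-Lie product $\gamma\bullet\nu$ is the sum over all ways of inserting $\nu$ into a vertex of $\gamma$, and its graded commutator is a Lie bracket. The loop order is additive under the bracket. Let $L$ be the graph with two vertices and one edge, and let $T$ be the graph with one vertex and one edge. Then
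\[
d=\tfrac12[L,-],\qquad \nabla=\tfrac12[T,-],\qquad D=d+\nabla
\]
are differentials. The first splits a vertex, and the second adds an edge between two distinct vertices.

Let $\GCt$ be the span of the connected graphs without tadpoles whose vertices have valence at least two. Graphs with double edges are zero. Let $\GC=\GC_2$ be the subspace in which all valences are at least three, and let $\GCb\subset\GC$ be the span of the graphs without cut vertex. All three spaces are closed under $d$, $\nabla$ and the bracket. (In the bracket of two graphs without cut vertex, the terms with a cut vertex are the one-point unions, and these cancel.) They are finite dimensional for each fixed number of edges. We denote by $\mF^g$ the part of loop order at least $g$.

We need the following known facts.
\begin{enumerate}[(G1)]
\item The inclusions $\GCb\subset\GC\subset\GCt$ are quasi-isomorphisms for $d$ in each loop order $\geq 2$, see \cite{CGV} and \cite[Proposition 3.4 and Appendix F]{Wgrt}. The loop order one part of $\GCt$ has the basis $L_5,L_9,L_{13},\dots$.
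\item We have $H^k_g=0$ for $k<0$, and the classes $\sigma_b$ exist \cite{Wgrt}.
\item The complex $(\GCt,D)$ is acyclic \cite{KWZ}.
\end{enumerate}
By (G1) and (G3), every $D$-cocycle in $\GC$ with an odd number of edges is $D$-exact in $\GC$. By (G1) and (G2), the class $\sigma_b$ is the leading term of a $D$-cocycle $\tilde\sigma_b\in\mF^b\GCb$.

A \emph{graph cycle} is a linear form on $\GC$ that is supported in one degree and one loop order and vanishes on the image of $d$. Equivalently, it is a linear combination of graphs that is closed under edge contraction.

\subsection{Two Maurer--Cartan elements}\label{sec:MC}
Fix a finite set $\Sigma$ of odd integers $\geq 3$, and odd variables $t_a$ for $a\in\Sigma$. For a non-empty subset $I\subset\Sigma$ let $t_I$ be the ordered product of the $t_a$, $a\in I$, and put
\[
e(I)=1+\sum_{a\in I}(2a-1),\qquad \nu(I)=\max I+|I|-1 .
\]
If $I=I'\sqcup I''$ with both parts non-empty, then
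\begin{equation}\label{equ:nu}
\nu(I')+\nu(I'')\geq \nu(I)+\min I-1.
\end{equation}

\begin{definition}
An \emph{admissible element} is a sum $\alpha=\sum_I t_I\alpha_I$, where $\alpha_I\in\GCb\otimes\R$ has $e(I)$ edges, such that
\[
D\alpha+\tfrac12[\alpha,\alpha]=0 .
\]
We denote by $\lambda_a(\alpha)$ the coefficient of the wheel $W_a$ in $\alpha_{\{a\}}$.
\end{definition}

\begin{lemma}\label{lem:MC}
There is a rational admissible element $\alpha$ with the following properties.
\begin{enumerate}[(i)]
\item $\alpha_{\{a\}}=\pm\tilde\sigma_a$. In particular $\lambda_a(\alpha)\neq 0$.
\item $\alpha_I\in\mF^{\nu(I)}$ for all $I$.
\item For $a<b$, the loop order $b+1$ part of $\alpha_{\{a,b\}}$ is a $d$-cocycle whose class is a multiple of $X_{a,b}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (G3) we may write $\tilde\sigma_a=D\ell_a$ with $\ell_a\in\GCt$. The loop order one part of $\ell_a$ is a multiple of $L_{2a-1}$.

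If $x=t_Ix_I$ is even, then $t_I^2=0$ implies that the gauge transformation by $x$ is
\[
\alpha\longmapsto\alpha+[x,\alpha]-Dx .
\]
Start with $\alpha=0$ and apply the gauge transformations by the elements $t_a\ell_a$, in decreasing order of $a$. We obtain a Maurer--Cartan element with coefficients in $\GCt$, given by
\[
\alpha_I=\pm[\ell_{a_1},[\dots,[\ell_{a_r},\tilde\sigma_b]\dots]]\qquad\text{for } I=\{a_1<\dots<a_r<b\}.
\]
It satisfies (i), (ii) and (iii).

We move it into $\GCb$ by induction on $|I|$. Suppose that $\alpha_J\in\GCb$ whenever $|J|<|I|$. The Maurer--Cartan equation shows that $\alpha_I$ is a $D$-cocycle in the quotient $\mF^{\nu(I)}\GCt/\mF^{\nu(I)}\GCb$, which is acyclic by (G1). Hence $\alpha_I-Dx_I\in\GCb$ for some $x_I\in\mF^{\nu(I)}$. The gauge transformation by $\pm t_Ix_I$ subtracts $Dx_I$ from $\alpha_I$ and adds $\pm[x_I,\alpha_J]$ to each $\alpha_{I\sqcup J}$. By \eqref{equ:nu} it preserves the three properties.
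\end{proof}

The second admissible element is analytic, and it is used only for Theorem \ref{thm:products}(i). Let $\omega_I$ be the product of the forms $\omega^{2a-1}$, $a\in I$. Brown \cite{Brown} showed that the integral of $\omega_I$ over the simplex of metrics on a graph with $e(I)$ edges converges, and that it vanishes if the graph has a tadpole, a cut vertex or a vertex of valence at most two. These integrals therefore define an element $\alpha_I^{\mathrm{can}}\in\GCb\otimes\R$. His Stokes formula \cite[Theorem 8.5]{Brown} has three kinds of terms, coming from contracting an edge, deleting an edge, and contracting a subgraph. In our notation it says that
\[
\alpha^{\mathrm{can}}=\sum_I\pm t_I\alpha_I^{\mathrm{can}}
\]
is admissible. By Brown--Schnetz \cite{BS} we have $\lambda_a(\alpha^{\mathrm{can}})\in\Q^\times\zeta(a)$.

\section{Cycles with one non-trivalent vertex}\label{sec:cycles}

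\subsection{The action of graphs}
Let $\mC$ be a $\Q$-linear rigid symmetric monoidal supercategory, closed under direct sums, summands and parity shifts. Let $V$ be an object and $\mO=\Sym(V^*)$, with product $\mu$. We write formulas as if $V$ were a super vector space with coordinates $x^i$. They stand for identities of morphisms in $\mC$, in which a free index is an open tensor leg and a summed index is a contraction. An identity that is polynomial in an even function stands for its polarizations.

Suppose that
\[
\Omega=\sum\omega^{ij}\partial_i\otimes\partial_j
\]
is an odd, graded symmetric, non-degenerate constant tensor, with inverse $\omega_{ij}$. Put $\{f,g\}=\mu\Omega(f\otimes g)$ and $\Delta=\frac12\sum\omega^{ij}\partial_i\partial_j$. A graph $\gamma$ with edges $e_1,\dots,e_n$ acts on an even function $f$ by
\[
\gamma(f)=\mu\,\Omega_{e_1}\cdots\Omega_{e_n}(f\otimes\dots\otimes f).
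\]
Here there is one factor $f$ for each vertex, and $\Omega_e$ acts on the factors at the endpoints of $e$. Thus $L(f)=\{f,f\}$ and $T(f)=2\Delta f$. Writing $\gamma'_f$ for the derivative of $\gamma$ at $f$, the Leibniz rule gives
\begin{equation}\label{equ:action}
(\gamma\bullet\nu)(f)=\gamma'_f(\nu(f)).
\end{equation}

Now let $S\in\mO$ be an even cubic function with $\{S,S\}=0$, and let $Q=\{S,-\}$. This is the same as a Lie algebra with an odd invariant scalar product. For $\gamma\in\GC$ we define
\[
F(\gamma):=\gamma'_S .
\]
So one vertex of $\gamma$, the \emph{apex}, carries the argument and all others carry $S$. A term can only be non-zero if the other vertices are all trivalent. It follows that $F(\gamma)$ is a differential operator with constant coefficients. Such operators form a graded commutative algebra. We identify an operator $G$ with the linear form $\phi\mapsto (G\phi)(0)$, whose value we write as $G\langle\phi\rangle$. The same conventions apply on $\mO\otimes\mO$.

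If the apex has valence $n$ and there are $v$ further vertices, all trivalent, then the graph has $e=(n+3v)/2$ edges and degree $k=2v-e=(v-n)/2$. Hence
\begin{equation}\label{equ:count}
\text{exactly $2k$ of the further vertices are not adjacent to the apex.}
\end{equation}

\begin{lemma}\label{lem:invariance}
Let $G$ be the operator defined by a graph with an apex that carries no tadpole, all other vertices being trivalent and labelled by $S$. Then $G\langle Q\phi\rangle=0$ for all $\phi$.
\end{lemma}
\begin{proof}
The linear vector fields $\mathcal L_i=[\partial_i,Q]=\pm\{\partial_iS,-\}$ preserve $\Omega$. They also annihilate $S$, since $\partial_i\{S,S\}=0$. Hence $G\langle\mathcal L_i\phi\rangle=0$. As $Q$ has quadratic coefficients,
\[
2Q\phi=\sum_i x^i\mathcal L_i\phi=\sum_i\pm\mathcal L_i(x^i\phi)\pm(\operatorname{div}Q)\,\phi ,
\]
and $\operatorname{div}Q$ is a multiple of the linear function $\Delta S$. In each term of $G\langle \Delta S\cdot\phi\rangle$ an edge joins $\Delta S$ to a vertex labelled by $S$. This gives zero, because $\{S,\Delta S\}=\pm\frac12\Delta\{S,S\}=0$.
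\end{proof}

\begin{lemma}\label{lem:cycle}
For all $\gamma\in\GC$ we have $F(d\gamma)=F(\nabla\gamma)=0$.
\end{lemma}
\begin{proof}
Every graph in $\nabla\gamma$ has two vertices of valence at least four, so $F(\nabla\gamma)=0$. The function $\gamma(S)$ is constant. Hence \eqref{equ:action} gives $F(d\gamma)=QF(\gamma)\pm F(\gamma)Q$. Evaluated at the origin, the first term vanishes because $Q$ does, and the second vanishes by Lemma \ref{lem:invariance}.
\end{proof}

\subsection{The recursion}
Let $\alpha$ be admissible. We write $F=F(\alpha)=\sum_{k\geq 0}F_k$, where $F_k$ comes from the graphs of degree $k$, and we set $F_k=0$ for $k<0$. For a constant coefficient operator $G$ define $G^i$ by $G^i\langle\phi\rangle=G\langle x^i\phi\rangle$.

\begin{prop}\label{prop:recursion}
For every $\phi$ with $\phi(0)=0$ we have
\[
2k\,F_k\langle\phi\rangle=F_{k-2}\langle S\phi\rangle\pm\sum_{p+q=k-1}\Bigl(\sum_{i,j}\omega_{ij}F_p^iF_q^j\Bigr)\langle\phi\rangle ,
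\]
where the sign is independent of $k$, $p$, $q$ and $\alpha$.
\end{prop}
\begin{proof}
Put $\beta=\frac12L+\frac12T+\alpha$, so that $\beta\bullet\beta=0$. Expand
\[
\beta(S+\phi)=\beta_0+\beta_1(\phi)+\tfrac12\beta_2(\phi,\phi)+\tfrac16\beta_3(\phi,\phi,\phi)+\cdots .
\]
Then $\beta_0=\Delta S+\alpha(S)$ is a polynomial of degree at most one, and
\[
\beta_1=Q+\Delta+F,\qquad \beta_2=\mu B,\qquad B=(1+\psi)\Omega+M .
\]
Here $M$ and $\psi$ are constant coefficient operators on $\mO\otimes\mO$, obtained by marking two vertices of $\alpha$ and labelling the others by $S$. The odd operator $M$ collects the terms in which the marked vertices are not adjacent. The even operator $\psi$ collects those in which they are adjacent, with the connecting edge removed. In each argument, $M$ involves at least three derivatives and $\psi$ at least two.

For an operator $G$ on $\mO$ write $G^{(2)}=G\otimes 1+1\otimes G$. The part of $(\beta\bullet\beta)(S+\phi)=0$ that is quadratic in $\phi$ reads
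\[
\beta_1\beta_2+\beta_2\beta_1^{(2)}+\beta_3(\beta_0,-,-)=0 .
\]
The last term vanishes, since $\beta_3$ differentiates each argument at least three times. For $G$ with constant coefficients define $\delta G$ by $G\mu=\mu(G^{(2)}+\delta G)$. In particular $\delta\Delta=\Omega$. The odd operators $B$ and $(\Delta+F)^{(2)}$ anticommute, and $Q$ vanishes at the origin. We conclude that
\begin{equation}\label{equ:quadratic}
(\Omega+\delta F)B+BQ^{(2)}=0
\end{equation}
as linear forms on $\mO\otimes\mO$.

We now isolate the terms of \eqref{equ:quadratic} with an edge between the two arguments. Enlarge $V$ by an even coordinate $s$ and an odd coordinate $\theta$. Keep $S$, and replace $\Omega$ by $\Omega+\Omega_0$, where $\Omega_0=\partial_\theta\otimes\partial_s+\partial_s\otimes\partial_\theta$. This does not change $F$, $M$ or $\psi$, since each of their edges meets a vertex labelled by $S$. Apply \eqref{equ:quadratic} for the enlarged space to $\theta f\otimes sg$, with $f,g\in\mO$. Only the terms linear in $\Omega_0$ contribute. Since $\Omega_0$ anticommutes with $B$ and with $Q^{(2)}$, these terms are
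\[
\bigl(-B+(\Omega+\delta F)(1+\psi)-(1+\psi)Q^{(2)}\bigr)\Omega_0 .
\]
As $\Omega_0(\theta f\otimes sg)=f\otimes g$, we obtain the identity of linear forms
\begin{equation}\label{equ:two vertex}
M=\delta F+\delta F\cdot\psi-\psi Q^{(2)}.
\end{equation}

First evaluate \eqref{equ:two vertex} on $x^i\otimes\phi$, for arbitrary $\phi$. Counting derivatives in the first argument leaves
\begin{equation}\label{equ:linear}
\psi\langle Qx^i\otimes\phi\rangle=F\langle x^i\phi\rangle=F^i\langle\phi\rangle .
\end{equation}
Next evaluate it on $S\otimes\phi$, with $\phi(0)=0$. The four terms are as follows.
\begin{itemize}
\item By \eqref{equ:count}, $M\langle S\otimes\phi\rangle=\sum_k2k\,F_k\langle\phi\rangle$.
\item We have $\delta F\langle S\otimes\phi\rangle=F\langle S\phi\rangle$.
\item In $\delta F\cdot\psi$, the factor $\psi$ must differentiate $S$ twice and $\delta F$ must do so once. The relevant part of $\delta F$ is the contraction of $\partial_i\otimes F^i$. Moreover, $\partial_iS$ is obtained from $Qx^j$ by lowering the index with $\omega_{ij}$. By \eqref{equ:linear} this term is $\pm(\sum\omega_{ij}F^iF^j)\langle\phi\rangle$.
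\item Since $QS=0$, the last term is $\psi\langle S\otimes Q\phi\rangle$. It vanishes by Lemma \ref{lem:invariance}.
\end{itemize}
This proves the sum over $k$ of the asserted identities. To separate them, note that $S$ may be rescaled and that the part of $F_k$ of order $n$ is homogeneous of degree $n+2k$ in $S$.
\end{proof}

\section{The queer weight system}\label{sec:queer}

\subsection{The category}
Let $K$ be the superalgebra generated by an odd element $J$ and an even central element $Y$, with the relation $J^2=1$. Since $[J,JY^n]=2Y^n$, the space $K/[K,K]$ has the basis $JY^n$, $n\geq 0$, and is purely odd.

We take for $\mC$ the rigid symmetric monoidal supercategory freely generated by a $K$-module $E$, compare \cite{KL,BCK}. Its objects are words in $E$ and $E^*$. The morphisms between two words form the space
\[
\bigoplus_{N}K^{\otimes\pi_0(N)}\otimes\Sym(K/[K,K]),
\]
where $N$ runs over the oriented one-dimensional cobordisms between them without closed components. To compose, one glues the cobordisms and multiplies the labels along each component, with Koszul signs. A closed component is replaced by the class of its label in $K/[K,K]$. Finally we add direct sums, summands and parity shifts. The scalars of $\mC$ are thus the free exterior algebra on the elements $\str(JY^n)$, $n\geq 0$.

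The formula $y\mapsto(-1)^{|y|}JyJ$ defines an involution of the algebra $E\otimes E^*$. Let $A$ be its fixed subalgebra, that is, the supercommutant of $J$. The other eigenspace is $JA$. The involution changes the sign of the supertrace. Hence $\str$ vanishes on $A$, and the trace form pairs $A$ perfectly with $JA$. It follows that
\[
\otr(y):=\tfrac12\str(Jy)
\]
is an odd trace on $A$, and that the pairing $\otr(yy')$ is non-degenerate. Let $\sum e_i\otimes e^i$ be its Casimir element.

\begin{lemma}\label{lem:sandwich}
There is a $\kappa\in\Q^\times$ such that the morphism $y\mapsto\sum\pm e_iye^i$ from $A$ to $A$, with Koszul signs, equals $y\mapsto\kappa\otr(y)1$.
\end{lemma}
\begin{proof}
For the algebra $E\otimes E^*$ the analogous morphism is $y\mapsto\str(y)1$. Passing to $A$ only inserts labels $J$ into this diagram. The result is odd, so it is a rational linear combination of $\str(Jy)1$ and of $\str(y)J=0$. No unlabelled circle occurs, so the coefficient can be computed for $E=\Q^{1|1}$. There $A$ has a basis $1,\epsilon$ with $\epsilon$ odd, $\epsilon^2=-1$ and $\otr(\epsilon)=1$. The Casimir element is $\pm(1\otimes\epsilon-\epsilon\otimes1)$, and taking $y=\epsilon$ gives $\kappa=\pm2$.
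\end{proof}

We apply Section \ref{sec:cycles} to $V=\Pi A$. The coordinates combine into an odd $A$-valued function $x$. We take $\Omega$ inverse to the trace form, and $S=\frac13\otr(x^3)$. Then $Qx=\pm x^2$. Associativity gives $Q^2=0$, and hence $\{S,S\}=0$.

We describe a constant coefficient operator $G$ by its symbol
\[
G(X)=G\bigl\langle e^{\otr(Xx)}\bigr\rangle ,
\]
a polynomial function of an even element $X$ of $A$. Put
\[
\xi_n=\otr(X^n),\qquad n\geq 0 .
\]
These functions are odd. Substituting $X=Y$ shows that they generate a free exterior algebra $\Lambda$ over $\Q$. In particular $\xi_0=\otr(1)\neq0$. The symbol of $F(\gamma)$ is a rational linear combination of products of circles labelled by words in $J$ and $X$, so it lies in $\Lambda$. By Lemma \ref{lem:cycle} we have constructed a linear map
\[
F\colon\GC\longrightarrow\Lambda\qquad\text{with}\qquad F\circ d=F\circ\nabla=0 .
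\]
In a given degree and loop order, the coefficient of any monomial in $F$ is a rational graph cycle.

\subsection{The recursion in the exterior algebra}
For a polynomial $G(y_1,\dots,y_r)$ we define $[G]\in\Lambda$ by linearity from
\[
[y_1^{n_1}\cdots y_r^{n_r}]=\xi_{n_1}\cdots\xi_{n_r}.
\]
It depends only on the antisymmetrization of $G$. If $G$ also depends on $X$, then $[G]$ lies in $\Lambda[X]$. Applying $\otr$ to it amounts to treating $X$ as an additional first variable $y_0$. Put
\[
w_b=[(y_1-y_2)^b].
\]
Let $\sP$ be the even derivation of $\Lambda$ given by $\sP[G]=[\sum_i\partial_i^3G]$. We also define two odd operators on $\Lambda[X]$ by
\[
\sA=\sum_{n\geq1}nX^{n-1}\frac{\partial}{\partial\xi_n},\qquad
\sB(fX^n)=\sum_{i+j=n-1}\xi_ifX^j\quad(f\in\Lambda).
\]
Clearly $\sA^2=0$. Also $\sB^2=0$, because the sum that defines it is symmetric in the indices of the two new odd factors.

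\begin{lemma}\label{lem:symbols} $ $
\begin{enumerate}[(i)]
\item For odd $b\geq3$ we have $F(W_b)=c_bw_b$ with $c_b\in\Q^\times$.
\item If $G$ has symbol $f\in\Lambda$, then the linear form $\phi\mapsto G\langle S\phi\rangle$ has symbol $\kappa_1\sP f$.
\item If $G,G'$ are odd, with symbols $f,f'$ in $\Lambda[t_a:a\in\Sigma]$, then $\sum\omega_{ij}G^iG'^j$ has symbol $\kappa_2\otr(\sA f\cdot\sA f')$.
\end{enumerate}
Here $\kappa_1,\kappa_2\in\Q^\times$ are constants.
\end{lemma}
\begin{proof}
Up to a non-zero factor, the symbol of $F(W_b)$ is the supertrace of $\ad_X^b$ on $A$. By Lemma \ref{lem:sandwich} the supertrace of $y\mapsto X^iyX^j$ is $\pm\kappa\xi_i\xi_j$, with a sign that is independent of $i$ and $j$. The binomial theorem gives (i).

On symbols, multiplication by $x$ becomes the odd $A$-valued vector field $\sD$ with $\sD e^{\otr(Xx)}=xe^{\otr(Xx)}$. We let it act on $A$-valued functions by multiplication from the left. Cyclicity of the trace and Lemma \ref{lem:sandwich} give
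\[
\sD\xi_n=\pm nX^{n-1},\qquad\sD X^n=\pm\kappa\sum_{i+j=n-1}\xi_iX^j,
\]
with signs independent of $n$. By the Leibniz rule, $\sD=\pm\sA\pm\kappa\sB$ on $\Lambda[X]$. Since $\sB$ vanishes on $\Lambda$, this proves (iii). It also shows that the symbol in (ii), namely $\frac13\otr(\sD^3f)$, is a fixed non-zero multiple of $\otr(\sA\sB\sA f)$.

Write $f=[G]$ with $G$ now an antisymmetric polynomial in $r$ variables, and denote its partial derivatives by subscripts. Then $\sA f=r[G_1(X,y_2,\dots,y_r)]$, and
\[
\sB\sA f=r\Bigl[\frac{G_1(X,y_2,\dots,y_r)-G_1(y_1,y_2,\dots,y_r)}{X-y_1}\Bigr].
\]
We apply $\sA$ again. The variables $y_2,\dots,y_r$ contribute equally, and $G_{12}(X,X,\dots)=0$ by antisymmetry. Therefore
\[
\sA\sB\sA f=\frac r2\bigl[G_{111}(X,y_2,\dots,y_r)\bigr]+r(r-1)\Bigl[\frac{G_{12}(y_1,X,y_3,\dots,y_r)}{X-y_1}\Bigr].
\]
The second polynomial is symmetric in $X$ and $y_1$, so its trace vanishes. The trace of the first term is $\frac12\sP f$.
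\end{proof}

We absorb the sign of Proposition \ref{prop:recursion} into $\kappa_2$. Define $P_k=\sum_It_IP_{I,k}$, with $P_{I,k}\in\Lambda$, by $P_{-1}=0$, $P_0=\sum_at_aw_a$ and
\begin{equation}\label{equ:P}
2k\,P_k=\kappa_1\sP P_{k-2}+\kappa_2\sum_{p+q=k-1}\otr(\sA P_p\cdot\sA P_q)\qquad(k\geq1).
\end{equation}

\begin{prop}\label{prop:values}
Let $\alpha$ be admissible, and let $\alpha_I^k$ be the degree $k$ part of $\alpha_I$. The part of $F(\alpha_I^k)$ with exactly $|I|+1$ factors $\xi$ is
\[
\Bigl(\prod_{a\in I}c_a\lambda_a(\alpha)\Bigr)P_{I,k}.
\]
\end{prop}
\begin{proof}
By Proposition \ref{prop:recursion} and Lemma \ref{lem:symbols}, the symbols $F_k$ satisfy \eqref{equ:P} up to terms that do not depend on $X$. Such terms have at most one factor $\xi$.

In a graph that contributes to $F_0$, all other vertices are adjacent to the apex by \eqref{equ:count}. They form a union of cycles, and there is just one cycle because the apex is not a cut vertex. So the graph is a wheel, and every term of $F_0$ has two factors $\xi$.

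The operator $\sP$ preserves the number of factors, while $\otr(\sA f\cdot\sA f')$ has one factor less than $ff'$. By induction on $k$, the coefficient of $t_I$ in $F_k$ has at most $|I|+1$ factors, and the terms with exactly this number satisfy \eqref{equ:P} among themselves. Their initial value is $\sum_ac_a\lambda_a(\alpha)t_aw_a$. Rescaling the $t_a$ gives the claim.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:ss}}

\subsection{Two wheels}
\begin{lemma}\label{lem:two}
Let $a\geq3$ and $b\geq2a-1$ be odd, and put $n=b-2a+4$. Then $P_{\{a,b\},2a-3}$ is a non-zero multiple of $\xi_0w_n$, and $\xi_0w_n\neq0$.
\end{lemma}
\begin{proof}
We have $\sP w_a=0$, so $P_{\{a\},k}=0$ for $k>0$, and likewise for $b$. Furthermore $\sA w_a=2a[(X-y_1)^{a-1}]$. Put $u=y_2-y_1$ and $v=y_3-y_1$. Then \eqref{equ:P} shows that $P_{\{a,b\},2j+1}$ is a non-zero multiple of
\[
\sP^j\,[u^{a-1}v^{b-1}].
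\]
On polynomials in $u$ and $v$ the operator $\partial_1^3+\partial_2^3+\partial_3^3$ acts as $-3\partial_u\partial_v(\partial_u+\partial_v)$. Take $j=a-2$, so that $n=b-2j$. We find
\[
(\partial_u\partial_v)^j(\partial_u+\partial_v)^j\,u^{j+1}v^{b-1}=\frac{(j+1)!\,(b-1)!}{n!}\bigl(n\,uv^{n-1}+j\,v^n\bigr).
\]
Exchanging $y_1$ and $y_3$ sends $(u,v)$ to $(u-v,-v)$. Since $n$ is odd, this gives $[uv^{n-1}]=-[(u-v)v^{n-1}]$, and so $[uv^{n-1}]=\frac12[v^n]$. Hence
\[
[n\,uv^{n-1}+j\,v^n]=\frac b2\,[v^n]=\pm\frac b2\,\xi_0w_n .
\]
Finally $n\geq3$, and the coefficient of $\xi_0\xi_1\xi_{n-1}$ in $\xi_0w_n$ is $\pm2n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\alpha$ be as in Lemma \ref{lem:MC} for $\Sigma=\{a,b\}$. Let $\chi$ be the loop order $b+1$ part of $\alpha_{\{a,b\}}$. It is a $d$-cocycle of degree $2a-3$, and its class is a multiple of $X_{a,b}$. By Proposition \ref{prop:values} and Lemma \ref{lem:two} we have $F(\chi)\neq0$. Since $F\circ d=0$, the cocycle $\chi$ is not exact. Thus $X_{a,b}\neq0$.

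Given $g$ and $k$ as in the theorem, take $a=(k+3)/2$ and $b=g-1$. Both are odd, $a\geq 3$, and $k\leq g-3$ is equivalent to $b\geq2a-1$.
\hfill\qed

\subsection{Proof of Theorem \ref{thm:ss}}
We keep the notation. The Maurer--Cartan equation gives
\[
D\alpha_{\{a,b\}}=\pm[\tilde\sigma_a,\tilde\sigma_b]\in\mF^{a+b}.
\]
Hence the class of $\chi$ is killed by $d_j$ for $j<a-1$, and $d_{a-1}$ sends it to $\pm[\sigma_a,\sigma_b]$. Suppose that this is zero on $E_{a-1}$. All later differentials of $\chi$ land in negative degrees, and so vanish by (G2). Then there is a $D$-cocycle $\tilde\chi\in\mF^{b+1}\GC$ whose leading term is cohomologous to $\chi$. It has $2a+2b-1$ edges, so it is $D$-exact. By Lemma \ref{lem:cycle}, the map $F$ vanishes on each loop order component of a $D$-exact element. This contradicts $F(\chi)\neq0$.
\hfill\qed

\section{Proof of Theorem \ref{thm:products}}

\subsection{One large wheel}
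Fix $a_1,\dots,a_r$ as in the theorem, and note that $a_1\geq r+1$. Let $I=\Sigma=\{a_1,\dots,a_r,b\}$ and $k_1=k_0-r(r-1)$.

\begin{lemma}\label{lem:large}
For all sufficiently large odd $b$ we have $P_{I,k_1}\neq0$.
\end{lemma}
\begin{proof}
Write $P_k=P_k'+t_bG_k$, where $P_k'$ and $G_k$ do not involve $t_b$. The elements $P'_k$ are independent of $b$. Put $\varphi_p(X)=\sA P_p'$, a polynomial in $X$ with even coefficients. The operation $f\mapsto\otr(\varphi_p\cdot\sA f)$ is the even derivation that sends $[y_1^n]$ to $[\varphi_p(y_1)\partial_1y_1^n]$. Since $\sP$ is an even derivation too, the $t_b$-linear part of \eqref{equ:P} can be solved by $G_k=[\tilde G_k]$, where $\tilde G_k$ is a polynomial in $y_1,y_2$ with even coefficients in $\Lambda[t_{a_1},\dots,t_{a_r}]$. Namely, we set $\tilde G_0=(y_1-y_2)^b$ and
\begin{equation}\label{equ:Gtilde}
2k\,\tilde G_k=\kappa_1(\partial_1^3+\partial_2^3+\sP)\tilde G_{k-2}+2\kappa_2\sum_{p+q=k-1}\bigl(\varphi_p(y_1)\partial_1+\varphi_p(y_2)\partial_2+\mathsf V_p\bigr)\tilde G_q .
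\end{equation}
Here $\sP$ and $\mathsf V_p=\otr(\varphi_p\cdot\sA(-))$ act on the coefficients only. Each $\tilde G_k$ is antisymmetric in $y_1,y_2$.

Substitute $y_1=y+z/2$ and $y_2=y-z/2$. Then
\[
\partial_1=\tfrac12\partial_y+\partial_z,\qquad\partial_2=\tfrac12\partial_y-\partial_z,\qquad\partial_1^3+\partial_2^3=3\partial_y\partial_z^2+\tfrac14\partial_y^3 .
\]
By induction, $\tilde G_k=z^{b-k}H_k(b)$ for $b\geq k$. Here $H_k$ is a polynomial in $b$ of degree at most $k$, whose coefficients are fixed polynomials in $y$, $z$, the $t_{a_i}$ and the $\xi_n$. Indeed, a factor $b$ arises only when $\partial_z$ acts on the power of $z$. The coefficient $h_k$ of $b^k$ in $H_k$ therefore satisfies $h_0=1$ and
\[
2k\,h_k=3\kappa_1\partial_yh_{k-2}+2\kappa_2\,\eta\,h_{k-1},\qquad\eta=\varphi_0(y+z/2)-\varphi_0(y-z/2).
\]
The solution of this recursion is
\begin{equation}\label{equ:exp}
\sum_kh_ks^k=\exp\Bigl(\kappa_2\sum_{l\geq0}\frac{(3\kappa_1/2)^l}{(2l+1)!!}\,s^{2l+1}\,\partial_y^l\eta\Bigr),
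\end{equation}
as one sees by applying $2s\partial_s-3\kappa_1s^2\partial_y$ to the exponent.

We have $\varphi_0(X)=-\sum_i2a_it_{a_i}[(X-y_1)^{a_i-1}]$. Hence
\[
\partial_y^l\eta\big|_{y=0}=-2z\sum_{i:\,a_i\geq l+2} t_{a_i}\,\frac{(-1)^{a_i-2-l}\,a_i!}{(a_i-2-l)!}\;\xi_{a_i-2-l}+O(z^3).
\]
Set $y=0$ in \eqref{equ:exp} and extract the coefficient of $t_{a_1}\cdots t_{a_r}\,\xi_0\cdots\xi_{r-1}\,z^r$. Pairing $t_{a_i}$ with $\xi_j$ requires $2l+1=2a_i-3-2j$. The coefficient is thus a determinant. After removing non-zero factors that depend only on the row or only on the column, it becomes
\[
s^{k_1}\det\Bigl(\frac{(2a_i-3)!!}{(2a_i-3-2j)!!}\Bigr)_{1\leq i\leq r,\ 0\leq j<r}.
\]
The entries of column $j$ are the values at the $a_i$ of a polynomial of degree $j$. So this is a non-zero multiple of a Vandermonde determinant.

Let $f(y_1,y_2)$ be the coefficient of $t_{a_1}\cdots t_{a_r}\xi_0\cdots\xi_{r-1}$ in $\tilde G_{k_1}$. We have shown that $f\neq0$ for large $b$. It remains to see that $f$ does not cancel in $[\tilde G_{k_1}]$. The coefficients of $\tilde G_{k_1}$ involve only $\xi_0,\dots,\xi_N$, for some $N$ independent of $b$. A non-zero homogeneous component of $f$ is divisible by $(y_1-y_2)^{b-k_1}$, so by Descartes' rule of signs it has more than $b-k_1$ monomials. At most $2N+2$ of them have an exponent $\leq N$. For large $b$, the polynomial $f$ therefore contains a monomial $y_1^py_2^q$ with $p,q>N$. By antisymmetry $p\neq q$, and the coefficient of $\xi_0\cdots\xi_{r-1}\xi_p\xi_q$ in $P_{I,k_1}$ is $\pm2$ times the coefficient of this monomial.
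\end{proof}

\subsection{End of proof of Theorem \ref{thm:products}}
By Lemma \ref{lem:large}, or by Lemma \ref{lem:two} if $r=1$, some monomial occurs in $P_{I,k_1}$. A graph with $e(I)$ edges and degree $k_1$ has loop order
\[
g=\nu(I)+\binom r2=b+\binom{r+1}2 .
\]
Let $z$ be the coefficient of this monomial in $F$, restricted to degree $k_1$ and loop order $g$. It is a rational graph cycle, and it also vanishes on the image of $\nabla$.

Apply Proposition \ref{prop:values} to $\alpha^{\mathrm{can}}$. It shows that the integral of $\omega_I$ over $z$ lies in $\Q^\times\prod_{a\in I}\zeta(a)$. Rescaling $z$ gives the formula in (i).

Now let $\alpha$ be as in Lemma \ref{lem:MC}. The same proposition gives $z(\alpha_I)\neq0$. For $r=1$ this is the last assertion of (i). By the Maurer--Cartan equation and \eqref{equ:nu},
\[
D\alpha_I\in\mF^{\nu(I)+a_1-1}\subset\mF^{g+1}.
\]
So $\alpha_I$ is a $D$-cocycle in $\mF^{\nu(I)}\GC/\mF^{g+1}\GC$. It is not exact, because $z$ vanishes on coboundaries. Hence one of the loop orders $\nu(I)+j$, $0\leq j\leq\binom r2$, has non-zero $d$-cohomology with $e(I)$ edges. This cohomology is $H^{k_0-2j}_{b+r+j}$, which proves (ii).
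\hfill\qed

\section{Remarks on the remaining degrees}
The map $F$ of Section \ref{sec:queer} is a sum over ribbon structures on the complement of the apex. A boundary component that receives $n$ edges from the apex contributes $\xi_n$. In these terms $X_{a,b}$ is detected by surfaces of genus $a-2$ with three boundary components, one of which receives no edge. This is the factor $\xi_0$ in Lemma \ref{lem:two}, and it is the reason why the finite dimensional queer Lie superalgebras do not suffice for our argument.

Since $\xi_0^2=0$, there can be only one such boundary component. For $r\geq 2$ we had to use $\xi_0\xi_1\cdots\xi_{r-1}$ instead, and this causes the indeterminacy $0\leq j\leq\binom r2$ in Theorem \ref{thm:products}(ii). We expect that $j=0$ always occurs, and more precisely that
\[
[L_{2a_1-1},[\dots,[L_{2a_r-1},\sigma_b]\dots]]\neq0
\]
for distinct odd $a_i\geq 3$ and large odd $b$. This would imply $H^k(\GC_2)\neq0$ for all but finitely many $k\geq0$. We have proved it only for $r=1$.

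\end{document}
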